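\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theor}{Theorem}[section]
\newtheorem{prop}[theor]{Proposition}
\newtheorem{lemma}[theor]{Lemma}
\newtheorem{cor}[theor]{Corollary}

\def\E{{\mathbb E}}
\def\Prob{{\mathbb P}}
\def\R{{\mathbb R}}
\def\CC{{\mathbb C}}
\def\HH{{\mathbb H}}
\def\eps{\varepsilon}
\def\ii{{\rm i}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\spec}{spec}
\newcommand{\av}[1]{\langle #1\rangle}

\title{The smallest singular value of polynomials in random matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $P(W)$ be a fixed non-commutative polynomial in independent $n\times n$ random matrices and their adjoints.
The matrices may be real or complex, Hermitian or not, and their independent subgaussian entries may be discrete.
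Suppose that the limiting singular value distribution of $P(W)$ gives mass of order $s^\alpha$, $\alpha>0$, to $[0,s]$.
We show that $s_{\min}(P(W))$ is of order $n^{-1/\alpha}$ and $\|P(W)^{-1}\|_{HS}$ is of order $n^{1/\alpha}$,
up to factors which are tight in $(0,\infty)$. The only exception is that, for odd $n$, the determinant of $P(W)$
may vanish identically. As a special case, we confirm a conjecture of Kr\"uger and Renfrew on the condition number
of structured Wigner-type matrices.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $W=(W_1,\dots,W_{d_0})$ is a tuple of independent $n\times n$ random matrices.
Each $W_i$ is real or complex, and is either Hermitian or has no symmetry. The four kinds may be mixed,
and the kind of $W_i$ does not depend on $n$. The entries of $\sqrt n\,W_i$ are independent up to the symmetry,
centered, of unit variance, and subgaussian with a fixed constant. The off-diagonal entries $\xi$ of a complex matrix
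satisfy $\E\xi^2=0$. Random sign matrices are the basic example.

For a single matrix without symmetry, the smallest singular value is of order $n^{-1}$ in this normalization.
This prediction of von Neumann and Goldstine \cite{vNG} was confirmed for Gaussian entries by Edelman \cite{Edelman}
and Szarek \cite{Szarek}, and for subgaussian entries by Rudelson and Vershynin \cite{RV1,RV2}.
Huang and Tikhomirov \cite{HT} considered the $k$-th power of a real Gaussian matrix. They found the order $n^{-(k+1)/2}$,
together with sharp small ball probabilities, and raised the problem of non-Gaussian entries.
Their proof depends on the rotational invariance and on the special form of the monomial.

The same question can be asked about any matrix $P(W)$ built from $W_i$ and $W_i^*$ by additions, multiplications and forming blocks.
There is a natural candidate for the answer. The empirical singular value distribution of $P(W)$
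converges to the law $\mu$ of $|P(w)|$, where the $w_i$ are free semicircular or circular operators.
If $\mu([0,s])$ is of order $s^\alpha$, then the quantile of $\mu$ at level $1/n$ is of order $n^{-1/\alpha}$.
For the $k$-th power one has $\alpha=2/(k+1)$, in agreement with \cite{HT}.
Kr\"uger and Renfrew \cite{KR} computed $\alpha$ for Wigner-type matrices with a block variance profile, and conjectured
that the quantile gives the order of the condition number for a wide class of ensembles.

Let us list what is known beyond powers. Lower bounds for $s_{\min}(P(W)-z)$ were obtained by Cook, Guionnet and Husson \cite{CGH}
for quadratic polynomials, and by Han \cite{Han1} for polynomials of any degree without adjoints. These works, as well as
\cite{CKMYZ,Han2}, are directed at convergence to the Brown measure, for which the correct order is not needed.
Sharp results are available for the shifted Ginibre matrix \cite{CES1}, and scaling limits at the origin are known for certain Gaussian
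block models \cite{EK}. For self-adjoint polynomials, Erd\H os, Kr\"uger and Nemish \cite{EKN} proved a local law under stability assumptions,
and Guionnet, Huang and Wang \cite{GHW} proved bulk universality for non-composite polynomials outside a finite set of energies.
The last result gives the order $n^{-1}$ at those energies, where $\alpha=1$.

We show that the quantile gives the correct order for every polynomial and all subgaussian entries.
We write $f=\Theta(g)$ if $C^{-1}g\le f\le Cg$. Constants $c,C>0$ may depend on $P$, on the kinds of the matrices and on the subgaussian constant,
but never on $n$.

\begin{theor}\label{th: main}
Let $P$ be a square matrix whose entries are non-commutative polynomials with complex coefficients in the variables $W_i$, $W_i^*$.
Assume that zero belongs to the support of $\mu$ and is not an atom. Then there is a rational number $\alpha\in(0,2)$ such that
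$\mu([0,s])=\Theta(s^\alpha)$ for $s\in(0,1]$, and
$$
\Prob\big\{s_{\min}(P(W))\geq t\,n^{-1/\alpha}\big\}\leq C\exp(-t^c),\qquad 2\le t\le n^c.
$$
Furthermore, unless $n$ is odd and $\det P$ vanishes identically on the $n\times n$ matrices of the given kinds,
$$
\Prob\big\{\|P(W)^{-1}\|_{HS}\geq t\,n^{1/\alpha}\big\}\leq \frac{C}{\log t},\qquad 2\le t\le n^c.
$$
\end{theor}

Here $\|\cdot\|_{HS}$ is the Hilbert--Schmidt norm, and the inverse of a singular matrix has infinite norm.
Since $1/s_{\min}(A)\le\|A^{-1}\|_{HS}$, both $n^{1/\alpha}s_{\min}(P(W))$ and $n^{-1/\alpha}\|P(W)^{-1}\|_{HS}$ are tight in $(0,\infty)$.

The assumptions on $\mu$ leave out nothing of interest. For a non-zero scalar polynomial, $\mu$ has no atom at zero \cite{SS}.
If zero is outside the support, then $s_{\min}(P(W))$ is of order one; see \cite{Anderson} and \eqref{eq: no outliers} below.
The exception for odd $n$ is necessary: the commutator of two real symmetric matrices is antisymmetric.
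The theorem is sharp in $n$, but we do not obtain the optimal dependence on $t$; see Subsection~\ref{ss: remarks}.

\begin{cor}
Let $(s_{lk})$ be a symmetric matrix with non-negative entries such that $\prod_l s_{l\pi(l)}>0$ for some permutation $\pi$.
Let $H$ be the Hermitian block matrix with blocks $\sqrt{s_{lk}}\,W_{lk}$, where $W_{lk}$, $l\le k$, are independent matrices as above
(Hermitian if $l=k$, without symmetry if $l<k$). Then $\|H\|\,\|H^{-1}\|\,n^{-1-\ell/2}$ is tight in $(0,\infty)$,
where $\ell\geq0$ is the chain length assigned to the zero pattern of $(s_{lk})$ in \cite{KR}.
\end{cor}

Indeed, $\alpha=2/(\ell+2)$ by \cite[Theorem~2.8]{KR}, and a generic symmetric matrix with this zero pattern is invertible.

The proof uses several known devices: linearization \cite{Higman,HaTh}, the method of characteristics \cite{vSW,CES2},
the Lindeberg replacement \cite{TV}, and the duality between the orthogonal and the symplectic Gaussian ensembles \cite{MW}.
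Irreducibility of a linearization also plays a central role in \cite{GHW}.
To our knowledge, the reduction of $s_{\min}$ to irreducible factors through determinants, and the way we treat those factors, are new.

\section{Proof}

Our starting point is that, for a Hermitian matrix $H$ with eigenvalues $\lambda_j$,
$$
\log|\det(H-\ii\eta)|-\log|\det H|=\frac12\sum_j\log\big(1+\eta^2/\lambda_j^2\big).
$$
If the expectation of this difference is bounded, then $s_{\min}(H)$ is unlikely to be much smaller than $\eta$.
Unlike the smallest singular value, the determinant is multiplicative, so the second term can be computed for one irreducible factor of $P$ at a time.
The difficulty is that both terms are of order $n$ and must be found up to a bounded error. We first introduce the notation.

\smallskip
{\it Ensembles.} Split each $W_i$ into its real and imaginary parts, and each of those into its symmetric and antisymmetric parts.
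Then $P(W)$ becomes a polynomial in Hermitian matrices $X_1,\dots,X_d$ with $X_i^\top=\eps_iX_i$, where $\eps_i=\pm1$ are fixed.
The vectors
$$\xi_{ab}:=\big(\sqrt{n/\eps_i}\,(X_i)_{ab}\big)_{i\le d}\in\R^d,\qquad a\le b,$$
are independent, centered and subgaussian, and we normalize the $X_i$ so that $\xi_{ab}$ has identity covariance for $a<b$.
Any tuple with these properties, and with subgaussian constant below a fixed large bound, is called a {\it real ensemble}.

We also use two Gaussian ensembles, labeled by $\sigma=\pm1$. Let $J$ be the identity if $\sigma=1$, and the standard symplectic matrix if $\sigma=-1$
(then $n$ is even). Put $B^\sharp:=JB^\top J^{-1}$ and $X_i:=(U_i+\eps_iU_i^\sharp)/\sqrt2$, where $U_i$ are independent GUE matrices with entries of variance $1/n$. Then
\begin{equation}\label{eq: covariance}
\E\, X_iBX_i=\frac1n(\Tr B)\,I+\frac{\sigma\eps_i}{n}\,B^\sharp,\qquad \E\,|\Tr BX_i|^2\le\frac2n\|B\|_{HS}^2 .
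\end{equation}
For $\sigma=1$ this is a real ensemble, denoted by $X^g$, and we assign $\sigma=1$ to all real ensembles.
The ensemble with $\sigma=-1$ is called {\it quaternionic}. Finally, $X^\theta:=\sqrt{1-\theta}\,X^0+\sqrt\theta\,X^g$,
where $X^0$ comes from $W$ and is independent of $X^g$.

\smallskip
{\it Pencils.} A pencil is an expression $L(X)=A_0\otimes I+\sum_{i\geq1}A_i\otimes X_i$ with fixed complex matrices $A_i$.
We write $L(x)$ for its value at a free semicircular family $x$ in a von Neumann algebra with a faithful trace $\tau$.
For a subspace $E$ put $LE:=\sum_{i\ge0}A_iE$. A square pencil is {\it irreducible} if $\dim LE>\dim E$ for every proper non-zero $E$;
equivalently, if no choice of bases makes it block triangular with square diagonal blocks.
The {\it Hermitization} of $L$ is the pencil $\big(\begin{smallmatrix}0&L\\L^*&0\end{smallmatrix}\big)$.

Let $H$ be a pencil with Hermitian $m\times m$ coefficients $A_i$, and put $S(T):=\sum_{i\geq1}A_iTA_i$.
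Let $\HH_m$ be the set of $m\times m$ matrices with positive definite imaginary part. We identify $Z$ with $Z\otimes I$, and denote by $\av\cdot$
the normalized trace (or $\tau$) applied to the second tensor factor. For $Z\in\HH_m$ set
$$
R(Z):=(H(X)-Z)^{-1},\qquad g(Z):=\av{R(Z)},\qquad M(Z):=\av{(H(x)-Z)^{-1}}.
$$
By \cite{HRS}, $M=M(Z)$ is the only solution in $\HH_m$ of
\begin{equation}\label{eq: MDE}
-M^{-1}=Z-A_0+S(M).
\end{equation}
In particular, $M$ is a semialgebraic function of $Z$. The logarithm of the Fuglede--Kadison determinant \cite{FK} is
\begin{equation}\label{eq: F}
F(Z):=(\Tr\otimes\tau)\log|H(x)-Z|=-\log|\det M|+\tfrac12\re\Tr MS(M).
\end{equation}
The last identity (cf.\ \cite{MS}) holds because both sides have differential $-\re\Tr(M\,dZ)$ and their difference vanishes at $\ii\infty$.
The first expression also defines $F(Z)\in[-\infty,\infty)$ when $\im Z\geq0$.

For $Y>0$ we use the norm $\|T\|_Y:=\|Y^{-1/2}TY^{-1/2}\|$ and its dual $|V|_Y$, which is the trace norm of $Y^{1/2}VY^{1/2}$ and increases with $Y$. Put
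$$
\chi(Z):=n\,|g(Z)-M(Z)|_{\im Z},\qquad N(\eta):=\eta\Tr\im M(\ii\eta),\qquad \mathcal N(\eta):=\Tr\frac{\eta^2}{H(X)^2+\eta^2}.
$$
Then $\chi\le2mn$ and $|\mathcal N(\eta)-nN(\eta)|\le\chi(\ii\eta)$. We say that $Z$ is {\it $K$-regular} if
$$n\im M(Z)\geq K(\im Z)^{-1}.$$
Informally, such a point sees at least $K$ eigenvalues in every direction of $\CC^m$. A congruence $(A_i,Z)\mapsto(B^*A_iB,B^*ZB)$ changes neither $\chi$ nor regularity.

The theorem will be deduced from three propositions. Their constants depend on the pencil, and $n$ is assumed to be large.

\begin{prop}\label{p: deterministic}
Let $H$ be a Hermitian pencil.
\begin{itemize}
\item[(a)] For any $Z\in\HH_m$ and $\kappa\in(0,1)$ there is $T>0$ with $\im M(Z+\ii T)=\kappa\,T^{-1}$. The point $Z+\ii T$ is then $\kappa n$-regular.
\item[(b)] For any $Z\in\HH_m$ and $T>0$, and for both $f=M$ and $f=g$,
$$|f(Z)-f(Z+\ii T)|_{\im Z}\le18\Tr\big(T\im f(Z+\ii T)\big).$$
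\item[(c)] Let $\im Z\geq0$, $T>0$ and $\nu(\lambda):=\lambda\Tr(T\im M(Z+\ii\lambda T))$. If $\nu(1)\le c$, then $\nu(\lambda)\le C\lambda^c\,\nu(1)$ for $\lambda\le1$,
and $0\le F(Z+\ii T)-F(Z)\le C\nu(1)$.
\item[(d)] If $H(x)$ is injective, then $N(\eta)\sim c\,\eta^\alpha$ as $\eta\to0$ for a rational $\alpha\in(0,2]$, and $\alpha=2$ only if $H(x)$ is invertible.
\end{itemize}
\end{prop}

\begin{prop}\label{p: local}
Let $H$ be a Hermitian pencil. There is a function $\mathcal C:\HH_m\to\R$, depending only on $H$ and the signs $\eps_i$,
such that the following holds for all real ensembles and for the quaternionic ensemble.
\begin{itemize}
\item[(a)] $\|\chi(Z)\|_{L_p}\le Cp^C$ for all $Z\in\HH_m$ and $p\geq1$.
\item[(b)] If $Z$ is $K$-regular, $K\le1$, then
$$\big|\E\log|\det(H(X)-Z)|-nF(Z)-\sigma\,\mathcal C(Z)\big|\le CK^{-C}.$$
\item[(c)] If $Z$ is $K$-regular, $K\le1$, then the values of $\E\log|\det(H(X)-Z)|$ for $X=X^0$ and for $X=X^\theta$ differ by at most $CK^{-C}(\theta+n^{-1/2})$.
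\end{itemize}
\end{prop}

\begin{prop}\label{p: irreducible}
Let $L$ be an irreducible pencil such that $L(x)$ is injective, let $H$ be its Hermitization, and let $1\le nN(\eta)\le2$. Then $\ii\eta$ is $c$-regular.
Further, let $X$ be the quaternionic ensemble, or $X^\theta$ with $\theta\geq n^{-c}$. If $n$ is odd, assume that $\det L(X)$ is not identically zero. Then
$$0\le\E\log|\det(H(X)-\ii\eta)|-\E\log|\det H(X)|\le C.$$
\end{prop}

We prove the theorem first and the propositions afterwards.

\subsection{Proof of Theorem~\ref{th: main}}

By Higman's linearization \cite{Higman}, there is a square pencil $L=U(P\oplus I)V$, where $U,V$ are polynomial matrices with polynomial inverses.
Hence the small singular values of $L(x)$ and $P(w)$ are the same up to bounded factors. So are those of $L(X^0)$ and $P(W)$ on the event $\max_i\|X_i^0\|\le C$,
which has probability at least $1-Ce^{-n}$. It is therefore enough to consider $L$.
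Let $H$ be its Hermitization. The operator $H(x)$ is injective and not invertible, so $N(\eta)\sim c\,\eta^\alpha$ with $\alpha\in(0,2)$ by Proposition~\ref{p: deterministic}(d).

For $k\geq1$ and $\lambda\in\R$ we have
$$
\frac{(s/k)^2}{\lambda^2+(s/k)^2}-\frac2{k^2}\cdot\frac{s^2}{\lambda^2+s^2}\le{\bf 1}_{\{|\lambda|<s\}}\le\frac{2s^2}{\lambda^2+s^2}.
$$
Since $\alpha<2$, we can fix $k$ so that $N(s/k)-2k^{-2}N(s)\geq cs^\alpha$ for small $s$. This gives $\mu([0,s])=\Theta(s^\alpha)$.
It also shows that on the event $s_{\min}(L(X^0))\geq s$ we have $\chi(\ii s/k)+2\chi(\ii s)\geq cns^\alpha$.
Taking $s=tn^{-1/\alpha}$ and applying Proposition~\ref{p: local}(a) with Markov's inequality, we get the first estimate of the theorem.

We turn to the second estimate. Define $\eta=\Theta(n^{-1/\alpha})$ by $nN(\eta)=1$. Apply Proposition~\ref{p: deterministic}(a) with $Z=\ii\eta$ and $\kappa=1/n$, and set $Y:=\eta+T$.
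The point $\ii Y$ is $1$-regular. By part (b) of the same proposition, $n\Tr(Y\im M(\ii Y))\le1+19m$, and then by part (c)
$$nF(\ii Y)=nF(0)+O(1).$$
In particular, $F(0)$ is finite.

In suitable orthonormal bases $L$ is block triangular with irreducible diagonal blocks $L_j$. We mark the objects related to the Hermitization $H_j$ of $L_j$ with the index $j$.
Both the usual and the Fuglede--Kadison determinants are multiplicative, so
$$|\det H(X)|=\prod\nolimits_j|\det H_j(X)|,\qquad F(0)=\sum\nolimits_jF_j(0).$$
Thus every $F_j(0)$ is finite and every $L_j(x)$ is injective. If $n$ is odd, no $\det L_j$ vanishes identically, by our assumption.
Define $\eta_j$ by $nN_j(\eta_j)=1$. Then $nF_j(\ii\eta_j)=nF_j(0)+O(1)$, again by Proposition~\ref{p: deterministic}(c).

Let $\widetilde\lambda_k$ be the eigenvalues of $Y^{-1/2}H(X)Y^{-1/2}$, and consider
$$
\Psi(X):=\log|\det(H(X)-\ii Y)|-\log|\det H(X)|=\frac12\sum_k\log\big(1+\widetilde\lambda_k^{-2}\big)\geq0 .
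$$
Fix $\theta=n^{-c}$ with a small $c$. We apply Proposition~\ref{p: local}(b) to $H$ at $\ii Y$ and to $H_j$ at $\ii\eta_j$, and Proposition~\ref{p: irreducible} to each $L_j$.
The terms of order $n$ cancel, and we obtain
$$
\E\,\Psi(X^\theta)=\mathcal B+O(1),\qquad\text{where }\ \mathcal B:=\mathcal C(\ii Y)-\sum\nolimits_j\mathcal C_j(\ii\eta_j).
$$
The individual terms of $\mathcal B$ can be of order $\log n$. To bound $\mathcal B$, we repeat the computation with the same $Y$ and $\eta_j$
for the quaternionic ensemble $X'$ of size $2n$. It gives
$$0\le\E\,\Psi(X')=-\mathcal B+O(1).$$
Hence $\E\,\Psi(X^\theta)\le C$.

It remains to remove the Gaussian component. For $t\geq2$ put
$$
\Psi_t(X):=\log|\det(H(X)-\ii Y)|-\log|\det(H(X)-\ii Y/t)|=\frac12\sum_k\log\frac{\widetilde\lambda_k^2+1}{\widetilde\lambda_k^2+t^{-2}},
$$
so that $0\le\Psi_t\le\Psi$. We have $\im M(\ii Y/t)\geq t^{-1}\im M(\ii Y)$, so $\ii Y/t$ is $t^{-2}$-regular. By Proposition~\ref{p: local}(c),
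$$\E\,\Psi_t(X^0)\le C+Ct^C(\theta+n^{-1/2})\le C',\qquad t\le n^{c'}.$$
If $s_{\min}(L(X^0))\le\eta/t$, then $\min_k|\widetilde\lambda_k|\le1/t$ because $Y\geq\eta$, and so $\Psi_t(X^0)\geq\frac12\log(t^2/2)$.
Therefore
$$\Prob\big\{s_{\min}(L(X^0))\le\eta/t\big\}\le C/\log t .$$
Finally, $\|L(X^0)^{-1}\|_{HS}^2\le\mathcal N(\eta)\big(\eta^{-2}+s_{\min}(L(X^0))^{-2}\big)$ and $\E\,\mathcal N(\eta)\le C$. The theorem follows.

\subsection{Proof of Proposition~\ref{p: deterministic}}

(a) Maximize $\kappa\log\det T-F(Z+\ii T)$ over $T>0$. By multiplicativity of the determinant, $F(Z+\ii T)\geq\log\det(\im Z+T)$.
So the function tends to $-\infty$ when an eigenvalue of $T$ tends to $0$ or $\infty$, and the maximum is attained. The gradient is $\kappa T^{-1}-\im M(Z+\ii T)$.

(b) The argument works for any self-adjoint $h$ in $M_m(\CC)\otimes\mathcal A$, where $\mathcal A$ has a normalized trace $\tau$. The norms $\|\cdot\|_1$, $\|\cdot\|_2$ refer to $\Tr\otimes\tau$.
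Let $Y=\im Z$, $R=(h-Z)^{-1}$, $\widehat R=(h-Z-\ii T)^{-1}$, and
$$
\Omega=T^{1/2}\widehat RT^{1/2},\qquad a=Y^{1/2}\widehat RT^{1/2},\qquad b=T^{1/2}\widehat RY^{1/2},\qquad k=(\Tr\otimes\tau)\im\Omega .
$$
Then $\|a\|,\|b\|\le1$ and $\im\Omega=\Omega^*\Omega+a^*a=\Omega\Omega^*+bb^*$, so $\|\Omega\|_2^2$, $\|a\|_2^2$ and $\|b\|_2^2$ are at most $k$. By the resolvent identity,
$$\Delta:=Y^{1/2}(R-\widehat R)Y^{1/2}=-\ii\,a(1+\ii\Omega)^{-1}b,\qquad\|\Delta\|\le2 .$$
Let $e$ be the spectral projection of $|1+\ii\Omega|$ for $[0,1/2]$. Since $\|\Omega e\|_2\geq\|e\|_2/2$, the trace of $e$ is at most $4k$.
The operator $\Delta_1=-\ii\,a(1-e)(1+\ii\Omega)^{-1}b$ satisfies $\|\Delta_1\|\le2$ and $\|\Delta_1\|_1\le2k$.
The difference $\Delta-\Delta_1$ factors through $e$ and has norm at most $4$, so $\|\Delta-\Delta_1\|_1\le16k$.
Thus $\|\Delta\|_1\le18k$, and $\av\cdot$ does not increase the trace norm.

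(c) The function $z\mapsto\Tr(TM(Z+zT))$ maps the upper half-plane to itself, so $\nu$ is positive and non-decreasing. Also, $\nu(\lambda)=\lambda\frac{d}{d\lambda}F(Z+\ii\lambda T)$.
It is enough to find $u\in(0,1)$ such that, for all $(Z,T)$, the inequality $\nu(1)\le u$ implies $\nu(u)\le\nu(1)/2$.
Both assertions then follow by iteration and integration.

Suppose there is no such $u$. By semialgebraic choice \cite{BCR}, we can select counterexamples $(Z_u,T_u)$ which depend semialgebraically on $u$.
Let $h(u)\in(0,u]$ be the corresponding value of $\nu(1)$. Then $f(u):=F(Z_u+\ii T_u)-F(Z_u+\ii uT_u)$ satisfies
$$\tfrac12\,h(u)\log(1/u)\le f(u)\le h(u)\log(1/u).$$
A semialgebraic function of one variable is given near $0+$ by a convergent Puiseux series.
By \eqref{eq: F}, $f(u)$ is the sum of such a series and a multiple of $\log u$. The multiple is zero since $f(u)\to0$.
Hence $f/h$ is asymptotic to a constant times a power of $u$, which contradicts the last display.

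(d) The function $N$ is semialgebraic and tends to zero, while $N(\eta)/\eta^2$ is non-increasing. This gives the asymptotics.
Let $\alpha=2$. Then $\rho_\eta:=(H(x)-\ii\eta)^{-1}$ converges in $L_2(\Tr\otimes\tau)$.
So $M=M(\ii\eta)$ converges to a Hermitian solution $M_0$ of \eqref{eq: MDE} at $Z=0$, and the derivative $DM[T]=\av{\rho_\eta T\rho_\eta}$ stays bounded.
Differentiating \eqref{eq: MDE} gives $DM[T]-MS(DM[T])M=MTM$. In the limit we see that $V\mapsto V-M_0S(V)M_0$ is onto.
By the implicit function theorem, $M(z)$ extends holomorphically to a neighborhood of $z=0$, and by uniqueness the extension is Hermitian for real $z$.
Hence $0\notin\spec H(x)$. This completes the proof.

\medskip
We record three consequences for later use. First, by (a) and (b), for every $Z\in\HH_m$ and $0<K<n$ there is a non-random $K$-regular point $\widehat Z$ such that
\begin{equation}\label{eq: reduction}
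\chi(Z)\le19\,\chi(\widehat Z)+36\,mK .
\end{equation}
For $K\geq n$ we simply have $\chi(Z)\le2mK$.

Second, let $f:\HH_m\to\HH_k$ be holomorphic. Harnack's inequality for the functions $w\mapsto v^*f(Z+2wT)v$ on the unit disc shows that
\begin{equation}\label{eq: Harnack}
\tfrac13\im f(Z)\le\im f(Z+T)\le3\im f(Z),\qquad\|f(Z+T)-f(Z)\|_{\im f(Z)}\le4
\end{equation}
whenever $\|T\|_{\im Z}\le1/2$.

Third, if $Z$ is $K$-regular and $K\le K'\le cn$, then
\begin{equation}\label{eq: chain}
\text{$Z+\ii T$ is $K'$-regular for some $T$ with }0<T\le(CK'/K)^C\im Z .
\end{equation}
Indeed, take $T$ from (a) with $\kappa=K'/n$, so that $\nu(1)=mK'/n$. We may assume that $\lambda:=\|T\|_{\im Z}\geq1$.
By \eqref{eq: Harnack} and the regularity of $Z$, we have $\nu(1/(2\lambda))\geq K/(6n)$. Now (c) bounds $\lambda$.

\subsection{Proof of Proposition~\ref{p: local}: the Gaussian ensembles}\label{ss: Gauss}

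Fix $n$ and $\sigma$. Let $\Lambda(m)$ be the supremum of $p^{-1/2}\|\chi(Z)\|_{L_p}$ over $p\geq2$, all Hermitian pencils of size $m$ and all $Z\in\HH_m$.
Clearly $\Lambda(m)\le2mn$ and $\Lambda(m)\le\Lambda':=\Lambda(2m)$. In this subsection, $\lesssim$ hides a factor $Cm^C$ with a universal $C$. We will show that
\begin{equation}\label{eq: recursion}
1+\Lambda(m)\lesssim(1+\Lambda(2m))^{3/4}.
\end{equation}
Since $(1+2^{j+1}mn)^{(3/4)^j}\to1$ as $j\to\infty$, iterating \eqref{eq: recursion} gives $\Lambda(m)\lesssim1$, which is assertion (a).

We absorb $A_0$ into $Z$. Let $X(t)$ be the Brownian motion with $X(1)$ distributed as our ensemble, and $H_t=\sum_iA_i\otimes X_i(t)$.
Let $R_t,g_t,M_t$ be the corresponding functions, so that $-M_t^{-1}=Z+tS(M_t)$. By uniqueness,
\begin{equation}\label{eq: subordination}
M_u\big(Z+(t-u)S(M_t(Z))\big)=M_t(Z),\qquad0\le u\le t .
\end{equation}

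\smallskip
{\it Step 1: products of two resolvents.} Let $R_t',M_t'$ correspond to another system $(A_i',Z')$. Define linear maps on $M_m(\CC)$ by
$$
\Gamma_t(T)=\av{R_tTR_t'},\qquad\Phi_t(V)=\Gamma_t\Big(\sum_iA_iVA_i'\Big),\qquad\Phi_\circ(V)=\sum_iM_tA_iVA_i'M_t' .
$$
The superscript $f$ will denote the free counterpart of a random object. Consider the pencil with coefficients $A_i\oplus A_i'$ at the point
$\mathbf Z=\big(\begin{smallmatrix}Z&T\\0&Z'\end{smallmatrix}\big)$. The upper right block of its resolvent is $R_tTR_t'$.
The same block of \eqref{eq: MDE} reads $(1-t\Phi_\circ)\Gamma^f_t(T)=M_tTM_t'$. Hence $1-t\Phi_\circ$ is invertible and
\begin{equation}\label{eq: Phi}
\Phi_t^f=(1-t\Phi_\circ)^{-1}\Phi_\circ .
\end{equation}
We need three choices of $(A_i',Z')$:
$$
{\rm(I)}\ \ (A_i,Z),\qquad{\rm(II)}\ \ (-A_i,-\widetilde Z^*),\ \ \widetilde Z\in\HH_m,\qquad{\rm(III)}\ \ (\eps_iA_i^\top,Z^\top).
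$$
In case (II) we have $R_t'=-R_t(\widetilde Z)^*$, and the trace of the map $\Phi_t$ equals
$$q_t(Z,\widetilde Z):=\frac1n\sum_i\Tr\Big(\Tr_m\big(R_t(Z)A_i\big)\,\Tr_m\big(R_t(\widetilde Z)A_i\big)^*\Big),$$
where $\Tr_m$ is the trace over the first tensor factor. In case (III) the $n\times n$ blocks satisfy $(R'_t)_{jk}=((R_t)_{kj})^\sharp$.
The trace of the map $V\mapsto\Phi_t(V^\top)$ then equals
$$b_t(Z):=\sum_i\eps_i\Tr\av{R_tA_iR_t^\sharp A_i},$$
where $\sharp$ acts on the second factor only. In this case $M_t'=M_t^\top$, so $\Phi_\circ$ commutes with transposition.

Suppose that $\im Z,\im\widetilde Z\geq Y/3$ for some $Y>0$. Put $Y'=Y$ in cases (I), (II) and $Y'=Y^\top$ in case (III), and let
$$r(Y):=\frac1n\Tr\big(Y^{-1}S(Y^{-1})\big)=\frac1n\sum_i\|Y^{-1/2}A_iY^{-1/2}\|_{HS}^2 .$$
If $\|Y^{-1/2}TY'^{-1/2}\|\le1/3$, then $\im\mathbf Z\geq\frac16\,Y\oplus Y'$. Hence the trace norm of $nY^{1/2}(\Gamma_t-\Gamma_t^f)(T)Y'^{1/2}$ is at most $6\chi(\mathbf Z)$.
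Moreover,
$$\Big\|Y^{-1/2}\sum_iA_iVA_i'\,Y'^{-1/2}\Big\|\le n\,r(Y)\,\|Y^{1/2}VY'^{1/2}\|.$$
Equip $M_m(\CC)$ with the trace norm of $Y^{1/2}VY'^{1/2}$, and let $T$ run over a basis. We get
\begin{equation}\label{eq: two resolvents}
\big\|\,\|\Phi_t-\Phi_t^f\|\,\big\|_{L_p}+\|q_t-q_t^f\|_{L_p}+\|b_t-b_t^f\|_{L_p}\lesssim\Lambda'\sqrt p\;r(Y).
\end{equation}
From now on, $\Gamma_t$ and $\Phi_t=\Gamma_tS$ refer to case (I). The maps $\Gamma_t$, $\Gamma_t^f$ and $S$ are symmetric for the pairing $\Tr(TV)$, and $\Gamma^f_t$ is the derivative of $M_t$.

\smallskip
{\it Step 2: the flow.} Let $Z$ be $K$-regular, $M=M_1(Z)$ and $Q=\im M$. Put
$$Z_t=Z+(1-t)S(M),\qquad Y_t=\im Z_t,\qquad r_t=r(Y_t).$$
Unless indicated otherwise, functions with the index $t$ are evaluated at $Z_t$. We have $M_t=M$ and $\dot Y_t=-S(Q)$. Since $\|B\|_{HS}^2\geq|\Tr B^2|$,
$$\frac d{dt}\Tr(Q^{-1}Y_t^{-1})=\sum_i\|Q^{-1/2}Y_t^{-1}A_iQ^{1/2}\|_{HS}^2\geq n\,r_t ,$$
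and therefore
\begin{equation}\label{eq: int r}
\int_0^1r_t\,dt\le m/K .
\end{equation}
Let $\delta_t=n(g_t-M)$ and $\chi_t=|\delta_t|_{Y_t}$, so that $\delta_0=0$. By It\^o's formula and \eqref{eq: covariance},
$$
d\delta_t=\Phi_t(\delta_t)\,dt+d\Xi_t,\qquad\Tr(T\,d\Xi_t)=-\Tr(R_tTR_t\,dH_t)+\frac\sigma2\,Db_t[T]\,dt,
$$
where $Db_t[T]$ is the derivative in the direction $T$. In the spirit of \cite{DPD}, we compare $\delta_t$ with the solution of the linear equation with non-random coefficients
$$d\zeta_t=\Phi_t^f(\zeta_t)\,dt+d\Xi_t,\qquad\zeta_0=0 .$$
Fix $p\geq2$ and put $\beta:=1+\Lambda'\sqrt p/K$.

\smallskip
{\it Step 3: the linear equation.} Fix $t$ and $T$ with $\|T\|_{Y_t}\le1$. For $|w|<1$ and $u\le t$ put
$$\omega_u(w)=Z_t+wT+(t-u)S\big(M_t(Z_t+wT)\big),\qquad T_u=\omega_u'(0).$$
Then $\omega_u(0)=Z_u$. Differentiating \eqref{eq: subordination}, we get $\Gamma_u^f(T_u)=\Gamma_t^f(T)$, so that $\dot T_u=-S\Gamma_u^f(T_u)$.
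Hence $\Tr(T\zeta_t)=\int_0^t\Tr(T_u\,d\Xi_u)$. Define the holomorphic functions
$$\mathbf b(w)=\int_0^tb_u(\omega_u(w))\,du,\qquad\mathbf q(w,w')=\int_0^tq_u\big(\omega_u(w),\omega_u(\overline{w'})\big)\,du .$$
The drift part of $\Tr(T\zeta_t)$ is $\frac\sigma2\mathbf b'(0)$. By \eqref{eq: covariance}, the quadratic variation of its martingale part is at most $2\,\partial_w\partial_{w'}\mathbf q(0,0)$.

We first bound the free counterparts. By \eqref{eq: subordination}, for fixed $w,w'$ the map $\Phi_\circ$ does not depend on $u$.
By \eqref{eq: Phi}, each of $\mathbf b^f$ and $\mathbf q^f$ is a sum of $m^2$ terms $\pm\int_0^t\lambda(1-u\lambda)^{-1}du$, where $\lambda$ is an eigenvalue of $\Phi_\circ$.
The segment $\{1-u\lambda:0\le u\le t\}$ avoids zero, so it is seen from zero at an angle less than $\pi$.
Thus $|\im\mathbf b^f|,|\im\mathbf q^f|\le\pi m^2$. Consequently, the non-constant Taylor coefficients of these functions are at most $2\pi m^2$ in absolute value.

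For $|w|\le1/2$ we have $\im\omega_u(w)\geq Y_u/3$ by \eqref{eq: Harnack}. So \eqref{eq: two resolvents} and \eqref{eq: int r} bound $\mathbf b-\mathbf b^f$ and $\mathbf q-\mathbf q^f$ there.
By Cauchy's formula, $\mathbf b'(0)$ and $\partial_w\partial_{w'}\mathbf q(0,0)$ have $L_{4p}$-norms $\lesssim\beta$.
We apply the Burkholder--Davis--Gundy inequality, whose constant is $C\sqrt p$, and let $T$ run over a basis. This gives
\begin{equation}\label{eq: zeta}
\big\|\,|\zeta_t|_{Y_t}\big\|_{L_{4p}}\lesssim\sqrt p\,\beta .
\end{equation}

\smallskip
{\it Step 4: the remainder.} The difference $V_t=\delta_t-\zeta_t$ is continuously differentiable, and
$$\dot V_t=\Phi_t(V_t)+(\Phi_t-\Phi_t^f)(\zeta_t).$$
Let $\|T\|_{Y_t}\le1$, that is, $\big(\begin{smallmatrix}Y_t&T\\T^*&Y_t\end{smallmatrix}\big)\geq0$.
Multiply this matrix by $R_t\oplus R_t^*$ on the left and by the adjoint on the right, and apply the completely positive map $S(\av\cdot)$ to each block.
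Since $R_tY_tR_t^*=R_t^*Y_tR_t=\im R_t$, we get
$$\begin{pmatrix}S(\im g_t)&S\Gamma_t(T)\\(S\Gamma_t(T))^*&S(\im g_t)\end{pmatrix}\geq0 .$$
Here $S(\im g_t)\le S(Q)+\frac1n\chi_tS(Y_t^{-1})\le S(Q)+\chi_tr_tY_t$. As $Y_t+hS(Q)=Y_{t-h}$, it follows that
$$\|T+hS\Gamma_t(T)\|_{Y_{t-h}}\le1+h\chi_tr_t,\qquad0<h\le t .$$
By duality, $|V+h\Phi_t(V)|_{Y_t}\le(1+h\chi_tr_t)|V|_{Y_{t-h}}$ for every $V$. Hence the Lipschitz function $|V_t|_{Y_t}$ satisfies almost everywhere
$$\frac d{dt}|V_t|_{Y_t}\le\chi_tr_t\,|V_t|_{Y_t}+\|\Phi_t-\Phi_t^f\|\,|\zeta_t|_{Y_t}.$$
By Gr\"onwall's inequality, as long as $\int_0^t\chi_ur_u\,du\le1$ we have
$$\chi_t\le\chi_t^*:=|\zeta_t|_{Y_t}+e\int_0^1\|\Phi_u-\Phi_u^f\|\,|\zeta_u|_{Y_u}\,du .$$
If the integral $\int_0^t\chi_ur_u\,du$ reaches the value $1$, then $\int_0^1\chi_u^*r_u\,du\geq1$. So in all cases
$$\chi_1\le\chi_1^*+\chi_1\int_0^1\chi_u^*r_u\,du .$$
By \eqref{eq: two resolvents}, \eqref{eq: int r} and \eqref{eq: zeta}, $\|\chi_t^*\|_{L_{2p}}\lesssim\sqrt p\,\beta^2$. Also, $\|\chi_1\|_{L_{2p}}\le\Lambda'\sqrt{2p}$.
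H\"older's inequality now gives $\|\chi(Z)\|_{L_p}\lesssim\sqrt p\,\beta^3$ for every $K$-regular $Z$.
Taking $K=\sqrt p\,(1+\Lambda')^{3/4}$ in \eqref{eq: reduction}, we obtain \eqref{eq: recursion}.

\smallskip
{\it Step 5: the determinant.} Along the same flow, It\^o's formula gives
$$
d\log\det(H_t-Z_t)=\Tr(R_t\,dH_t)+\Big(\frac n2\Tr MS(M)-\frac1{2n}\Tr\delta_tS(\delta_t)-\frac\sigma2\,b_t\Big)dt,
$$
and $H_0-Z_0=M^{-1}\otimes I$. We have $\frac1n|\Tr\delta_tS(\delta_t)|\le r_t\chi_t^2$, and we now know that $\E\chi_t^2\lesssim1$ and $\Lambda'\lesssim1$.
Take real parts and expectations, and use \eqref{eq: F}, \eqref{eq: two resolvents} and \eqref{eq: int r}. This proves assertion (b) with
$$\mathcal C(Z):=-\frac12\re\int_0^1b_t^f(Z_t)\,dt,$$
which depends neither on $n$ nor on $\sigma$.

\subsection{Proof of Proposition~\ref{p: local}: general entries}

Fix the pencil and $n$. Let $\Lambda_p$ be the supremum of $1+\|\chi(Z)\|_{L_p}$ over all $Z\in\HH_m$ and all real ensembles.
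Let $Z$ be $K$-regular, $M=M(Z)$ and $Q=\im M$.

\smallskip
{\it Step 1: entries of the resolvent.} Let $\mathcal I\subset[n]$, $|\mathcal I|\le3$. Denote by $R_{\mathcal I}$ the principal submatrix of $R$ of size $m|\mathcal I|$ given by $\mathcal I$,
and by $\xi_{\mathcal I}$ the collection of $\xi_{ab}$ with $a,b\in\mathcal I$. The symbol $\sup_{\mathcal I}$ stands for the supremum over all tuples obtained from $X$
by multiplying these $\xi_{ab}$ by numbers from $[-1,1]$. Put
$$\mathcal Y:=1+\|\xi_{\mathcal I}\|+\sup\nolimits_{\mathcal I}\|R_{\mathcal I}(Z)-M\|_Q .$$
We claim that
\begin{equation}\label{eq: entries}
\|\mathcal Y\|_{L_p}\le Cp^C(1+\Lambda_{Cp}/K)^C .
\end{equation}

Let $q\geq2$ and $\max(K,\Lambda_q)\le K'\le cn$, and take the $K'$-regular point $Z'=Z+\ii T$ from \eqref{eq: chain}. Put $M'=M(Z')$.
After a congruence, $\im M'=I$. Then $\im Z'\geq K'/n$, and the matrix $Y_0:=\im(-M'^{-1})=\im Z'+\sum_{i\geq1}A_i^2$ satisfies
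$$\|Y_0^{-1/2}A_i\|\le1\quad(i\geq1),\qquad\|Y_0^{-1/2}\|\le\sqrt{n/K'} .$$
Let $\widehat R$ be the resolvent at $Z'$ of the matrix $H(X)$ with the indices $\mathcal I$ removed. Denote its $m\times m$ blocks by $\widehat R_{kl}$, and put $\widehat g=\frac1n\sum_k\widehat R_{kk}$.
By Schur's formula and \eqref{eq: MDE}, $-R_{\mathcal I}(Z')^{-1}=-M'^{-1}+\Delta$, where for $a,b\in\mathcal I$
$$
\Delta_{ab}=-\sum_iA_i(X_i)_{ab}+\delta_{ab}S(\widehat g-M')+\sum_{i,j}A_i\Big(\sum_{k,l\notin\mathcal I}(X_i)_{ak}\widehat R_{kl}(X_j)_{lb}-\delta_{ij}\delta_{ab}\,\widehat g\Big)A_j .
$$
The first term has $\|\cdot\|_{Y_0}$-norm at most $C\|\xi_{\mathcal I}\|/\sqrt{K'}$. Next, $R-\widehat R\oplus0$ has rank at most $3m$, so
\begin{equation}\label{eq: rank}
n\,|g(Z')-\widehat g|_{\im Z'}\le6m,
\end{equation}
and $\|\widehat g-M'\|\le(\chi(Z')+6m)/K'$. The expression in the large brackets is, given $\widehat R$, a centered quadratic form in independent subgaussian vectors.
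By Burkholder's inequality, its conditional $L_q$-norm is at most $Cq^C\|\widehat R\|_{HS}/n$. Finally, $\|\widehat R\|_{HS}^2\le n^2\Tr(\im\widehat g)/K'$. Altogether,
$$\big\|\sup\nolimits_{\mathcal I}\|\Delta\|_{Y_0}\big\|_{L_q}\le Cq^C\sqrt{\Lambda_q/K'} .$$

Suppose that $\|\Delta\|_{Y_0}\le1/2$. Then \eqref{eq: Harnack} for the map $B\mapsto-B^{-1}$ gives $\|R_{\mathcal I}(Z')-M'\|_{\im M'}\le4$.
By \eqref{eq: chain}, $Z$ and $Z'$ can be joined by $O(\log(2K'/K))$ steps of the size allowed in \eqref{eq: Harnack}.
Applying \eqref{eq: Harnack} to the maps $R_{\mathcal I}$ and $M$ at each step, we get $\|R_{\mathcal I}(Z)-M\|_Q\le(CK'/K)^C$. Thus
$$\Prob\big\{\sup\nolimits_{\mathcal I}\|R_{\mathcal I}(Z)-M\|_Q>(CK'/K)^C\big\}\le\big(Cq^C\Lambda_q/K'\big)^{q/2}.$$
This remains true for $K'>cn$, because $\|R_{\mathcal I}(Z)-M\|_Q\le2n/K$ always. Integrating the tail, with $q$ a large multiple of $p$, we obtain \eqref{eq: entries}.

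Now apply a congruence which makes $Q=I$. Then $\|M^{-1}\|\le1$ and $M(\im Z+\sum_{i\geq1}A_i^2)M^*=I$, so $\|MA_i\|\le1$ and $\|A_i\|\le1$ for $i\geq1$.
If $\|T\|_{\im Z}\le1$ and $|w|\le1/2$, then \eqref{eq: Harnack} gives $\|R_{\mathcal I}(Z+wT)A_i\|\le C\mathcal Y$.
Let $\partial^k$ be a partial derivative of order $1\le k\le6$ in the coordinates of $\xi_{\mathcal I}$.
Such a derivative of the logarithm of the determinant is a sum of traces of products of $k$ factors of this form. Hence
\begin{equation}\label{eq: derivatives}
\sup\nolimits_{\mathcal I}\big|\partial^k\log\det(H(X)-Z-wT)\big|\le Cn^{-k/2}\,\mathcal Y^k .
\end{equation}
By Cauchy's formula in $w$, the same bound holds for $\partial^k\phi$, where $\phi:=n\Tr T(g(Z)-M)$.

\smallskip
{\it Step 2: replacement.} Let $f$ be a smooth function of $X$ which is invariant under simultaneous conjugation of the $X_i$ by diagonal sign matrices.
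Assume that, for all real ensembles, all $|\mathcal I|\le3$ and $1\le k\le6$,
$$\E\,(1+\|\xi_{\mathcal I}\|)^5\sup\nolimits_{\mathcal I}|\partial^kf|\le\mathcal K\,n^{-k/2}.$$
Let $X,X'$ be real ensembles such that the mixed moments of $\xi_{ab}$ and $\xi_{ab}'$ of order at most four differ by at most $\theta$. We claim that
\begin{equation}\label{eq: Lindeberg}
|\E f(X)-\E f(X')|\le C\mathcal K\,(\theta+n^{-1/2}).
\end{equation}
Replace the vectors one at a time, and expand $f$ at $\xi_{ab}=0$. A diagonal vector contributes at most $C\mathcal K(\theta n^{-1}+n^{-3/2})$.
For $a<b$, the terms of order at most two cancel. The fourth order contributes at most $C\mathcal K\theta n^{-2}$, and the remainder at most $C\mathcal Kn^{-5/2}$.
The third order contributes at most $C\theta\max|\E f_3|$, where $f_3$ is a third derivative of $f$ in $\xi_{ab}$, taken at $\xi_{ab}=0$.

Here we use a parity argument (cf.\ \cite{SX}). By the invariance of $f$, the function $f_3$ changes sign when all off-diagonal entries in the row and column $a$ change sign.
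Change these signs one position $\{a,l\}$ at a time. This preserves the first two moments, so by Taylor's formula with $\mathcal I=\{a,b,l\}$ each step changes $\E f_3$ by at most $C\mathcal Kn^{-3}$.
Hence $2|\E f_3|\le C\mathcal Kn^{-2}$, and \eqref{eq: Lindeberg} follows by summation.

\smallskip
{\it Step 3: conclusion.} Let $p$ be a positive integer, and let $\mathcal M$ be the supremum of $\|\phi\|_{L_{2p}}$ over all real ensembles.
By the rank bound used in \eqref{eq: rank}, a change of $\xi_{\mathcal I}$ changes $\phi$ by at most $12m$.
So, by \eqref{eq: entries}, \eqref{eq: derivatives} and H\"older's inequality, the function $f=|\phi|^{2p}$ satisfies the assumption of Step 2 with
$$\mathcal K=Cp^C(1+\Lambda_{Cp}/K)^C(C+\mathcal M)^{2p-1}.$$
Comparing with $X^g$ and using Subsection~\ref{ss: Gauss}, we get $\mathcal M^{2p}\le(Cp)^p+C\mathcal K$. If $\mathcal M\geq Cp$, then $(C+\mathcal M)^{2p-1}\le e^2\mathcal M^{2p-1}$.
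So in any case $\mathcal M\le Cp^C(1+\Lambda_{Cp}/K)^C$.
Letting $T$ run over a basis and using \eqref{eq: reduction}, we find
$$\Lambda_p\le Cp^C(1+\Lambda_{Cp}/K)^C+CK,\qquad K>0 .$$
Optimizing over $K$ gives $\Lambda_p\le Cp^C\Lambda_{Cp}^{1-c}$. Since $\Lambda_q\le1+2mn$ for all $q$, iteration yields $\Lambda_p\le Cp^C$. This is assertion (a).

For $f=\log|\det(H(X)-Z)|$ and $K\le1$, we can now take $\mathcal K=CK^{-C}$. Then \eqref{eq: Lindeberg} transfers assertion (b) from $X^g$ to all real ensembles.
It also gives (c), because the moments for $X^0$ and $X^\theta$ differ by $O(\theta)$.

\subsection{Proof of Proposition~\ref{p: irreducible}}

We use the absence of outliers for Kronecker random matrices \cite[Theorem~4.7]{AEKN}: for every Hermitian pencil $H$ and all $\eps,D>0$,
\begin{equation}\label{eq: no outliers}
\Prob\big\{\spec H(X)\subset\spec H(x)+[-\eps,\eps]\big\}\geq1-C_{H,\eps,D}\,n^{-D}.
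\end{equation}
It holds for $X=X^\theta$, uniformly in $\theta\in[0,1]$. It also holds for the quaternionic ensemble, since under the identification $\CC^n=\CC^2\otimes\CC^{n/2}$
each $X_i$ is a pencil in independent Gaussian Hermitian matrices. The variances of the diagonal entries affect the limiting equation only
through factors $1+O(1/n)$ in the coefficients.

Call a non-random sequence of tuples $X$, of sizes $n\to\infty$, {\it tame} if for every Hermitian pencil the inclusion in \eqref{eq: no outliers} holds with $\eps=o(1)$.
It is enough to check this for a countable dense family of pencils which includes the $X_i$ themselves.
We identify a vector $v\in\CC^k\otimes\CC^n$ with a $k\times n$ matrix $V$, and put $\rho(v):=VV^*$.

\begin{lemma}\label{l: support}
Let $L$ be any pencil. Assume that, along a tame sequence, unit vectors $v$ satisfy $L(X)v\to0$ and $\rho(v)\to\rho$.
Then the range $E$ of $\rho$ satisfies $\dim LE\le\dim E$.
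\end{lemma}

\begin{proof}
First let $T=B_0\otimes I+\sum_iB_i\otimes X_i$ be a rectangular pencil with $\dim TE>\dim E$ for all $E\neq0$. We show that $T(x)$ is bounded from below.
Let $U$ be a tuple of independent GUE matrices, so that $T(U)v$ corresponds to $B_0V+\sum_iB_iVU_i^\top$.
Fix $\rho_0\geq0$ of trace one, with range $E$ of dimension $j$, and put $E_1=\sum_{i\geq1}B_iE$. Consider the vectors $v$ with $\rho(v)=\rho_0$.

If $B_0E\not\subset E_1$, then projecting onto $E_1^\perp$ shows that $\|T(U)v\|$ is bounded from below by a positive constant.
Otherwise $\dim E_1\geq j+1$. Let $\Pi$ be an $n\times(n-j)$ isometry with $V\Pi=0$.
The columns of $\sum_iB_iVU_i^\top\Pi$ are independent complex Gaussian vectors with covariance $\frac1n\sum_{i\geq1}B_i\rho_0B_i^*$, whose rank is $\dim E_1$. Hence for small $\eps$
$$\Prob\{\|T(U)v\|\le\eps\}\le(C\eps)^{2(j+1)(n-j)}.$$
Our set of vectors has a $\delta$-net of cardinality at most $(C/\delta)^{2jn}$, and $\|T(U)\|\le C$ with probability tending to one.
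By the union bound, $\|T(U)v\|\geq\eps/2$ on the whole set with probability tending to one, provided that $\eps=\eps(\rho_0)$ is small.

In both cases, by the polar decomposition of $V$, a lower bound persists for $\rho(v)$ in a neighborhood of $\rho_0$.
By compactness, $s_{\min}(T(U))\geq c$ with probability tending to one. As the spectral distribution of $T(U)^*T(U)$ converges to that of $T(x)^*T(x)$, the operator $T(x)$ is bounded from below.
Equivalently, the Hermitian pencil $\big(\begin{smallmatrix}0&T^*\\T&-I\end{smallmatrix}\big)$ is invertible at $x$.
So $T(X)$ is eventually bounded from below along every tame sequence.

Now let $E$ be the range of $\rho$, and let $E_0$ be a maximal subspace of $E$ with $\dim LE_0\le\dim E_0$. Suppose that $E_0\neq E$.
By maximality, the compression $T$ of $L$ acting from $E\ominus E_0$ to $(LE_0)^\perp$ is of the above type.
If $v'$ is the component of $v$ in $(E\ominus E_0)\otimes\CC^n$, then $T(X)v'\to0$, and hence $v'\to0$. This contradicts the definition of $E$.
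\end{proof}

From now on, $L$ is the pencil from the proposition, with $r\times r$ coefficients $A_i$. Since $L(x)$ is injective, it has dense range, and $L\CC^r=\CC^r$.
Put $\eps_0=1$, and let $L'$ be the pencil with coefficients $A_i'=\eps_iA_i^\top$. The pencils $L'$ and $L^*$ are irreducible as well.

By Lemma~\ref{l: support}, along a tame sequence there is $c>0$ such that, for large $n$, all left and right singular vectors $v$ of $L(X)$ with singular value at most $c$ satisfy $\rho(v)\geq c$.
For $s\in(0,1]$, the remaining singular values contribute at most $Cs$ to $\Tr\im g(\ii s)$, while $\im g(\ii s)\geq cs$. Therefore $\im g(\ii s)\geq c\Tr\im g(\ii s)$.
The Gaussian ensemble is almost surely tame, and $g(\ii s)\to M(\ii s)$ for it, so the same inequality holds for $M$. As $nN(\eta)\geq1$, the point $\ii\eta$ is $c$-regular.

The main part of the proof is the estimate
\begin{equation}\label{eq: small ball}
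\Prob\{s_{\min}(L(X))\le u\eta\}\le C_D\,u+n^{-D},\qquad u\in(0,1],
\end{equation}
for any fixed $D$. If $L(x)$ is invertible, it follows from \eqref{eq: no outliers}. So assume that $L(x)$ is not invertible.
Then $A_i\neq0$ for some $i\geq1$, and $\eta=\Theta(n^{-1/\alpha})$ with $\alpha<2$.

Consider the bilinear form $[u,v]=u^\top(I\otimes J^{-1})v$ on $\CC^r\otimes\CC^n$. It satisfies $[u,v]=\sigma[v,u]$ and $[u,L(X)v]=[L'(X)u,v]$.
Call $L$ {\it skew} if $(BL)'=-\sigma BL$ for some invertible $r\times r$ matrix $B$. In this case we replace $L$ by $BL$ in the proof of \eqref{eq: small ball};
this changes $s_{\min}$ and $N(\eta)$ by bounded factors. The matrix $(I\otimes J^{-1})L(X)$ is then antisymmetric.
Its size is even, since otherwise $n$ would be odd and $\det L$ would vanish identically. So all singular values of $L(X)$ have even multiplicity.

The next lemma says that Gaussian noise moves a small singular value to first order. For vectors $a,b$ put
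$$\mathcal V(a,b):=n\,\E\Big|b^*\Big(\sum_{i\geq1}A_i\otimes G_i\Big)a\Big|^2,$$
where $G$ is the Gaussian ensemble with the given $\sigma$.

\begin{lemma}\label{l: nondegenerate}
There is $c=c_D>0$ such that the following holds with probability at least $1-n^{-D}$. If $s_{\min}(L(X))\le c$, then there are unit vectors $a,b$ with
$\|L(X)a\|=\|L(X)^*b\|=s_{\min}(L(X))$ and $\mathcal V(a,b)\geq c$.
\end{lemma}

\begin{proof}
Suppose not. By \eqref{eq: no outliers} and a diagonal argument, there is a tame sequence of realizations along which $s_{\min}(L(X))\to0$ and $\mathcal V(a,b)\to0$ for every choice of $a,b$.
Define the unit vector $a'$ by $b^*v=[a',v]$. Then $\|L'(X)a'\|=\|L(X)^*b\|\to0$.
If $L$ is skew, then $L'=-\sigma L$ and the smallest singular value is multiple, so we can choose $b$ so that $a'\perp a$.

Passing to a subsequence, assume that $\rho\big((a,a')\big)$ converges to a matrix with range $E\subset\CC^r\oplus\CC^r$.
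We have $J^{-1}G_i=(\widetilde U_i+\sigma\eps_i\widetilde U_i^\top)/\sqrt2$, where $\widetilde U_i=J^{-1}U_i$ has uncorrelated entries of variance $1/n$.
Hence, if $V$ is the $2r\times n$ matrix of $(a,a')$, then
$$\mathcal V(a,b)=\frac12\sum_{i\geq1}\|V^\top\mathbf A_iV\|_{HS}^2,\qquad\mathbf A_i=\begin{pmatrix}0&\sigma A_i'\\A_i&0\end{pmatrix}.$$
This expression is a continuous function of $VV^*$. It follows that the bilinear forms $\mathbf A_i$, $i\geq1$, vanish on $E$. In particular, $E\neq\CC^{2r}$.

By Lemma~\ref{l: support} for $L$ and for $L'$, the subspace $E$ projects onto both summands. Let $E_0$ be its intersection with the second summand. By Lemma~\ref{l: support} for $L\oplus L'$,
$$r+\dim L'E_0\le\dim(L\oplus L')E\le\dim E=r+\dim E_0 .$$
Since $L'$ is irreducible and $E\neq\CC^{2r}$, we get $E_0=0$. Thus $E$ is the graph of an invertible matrix $B$, and $(L\oplus L')E$ is the graph of a matrix $\widetilde B$. This means that
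$$A_i'B=\widetilde BA_i\quad(i\geq0),\qquad B^\top A_i+\sigma A_i'B=0\quad(i\geq1).$$
Transposing the first relation gives $B^\top A_i=A_i'\widetilde B^\top$. So the matrix $\Delta=B^\top+\sigma\widetilde B$ satisfies
$$\Delta A_i=0\quad(i\geq1),\qquad\Delta A_i=\sigma A_i'\Delta^\top\quad(i\geq0).$$
By the first identity $\Delta$ is singular, and by the second $L(\ker\Delta^\top)\subset\ker\Delta$. Irreducibility forces $\Delta=0$.
Then $(B^\top L)'=-\sigma B^\top L$, so $L$ is skew.

By our normalization, $A_i'=-\sigma A_i$, and the relations become $A_iB=B^\top A_i$ for $i\geq0$.
If $\lambda$ is an eigenvalue of $B$, then $L$ maps $\ker(B-\lambda)$ into $\ker(B^\top-\lambda)$. By irreducibility $B=\lambda I$.
Hence $a'-\lambda a\to0$, which is impossible for orthogonal unit vectors.
\end{proof}

We also need a Wegner-type inequality for general Gaussian matrices. It requires no information on the local density of states except a bound on $\mathcal N(\eta)$.

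\begin{lemma}\label{l: Wegner}
Let $H=H_0+\sum_\nu\gamma_\nu D_\nu$, where $\gamma_\nu$ are independent standard Gaussian variables and $H_0,D_\nu$ are fixed Hermitian matrices.
Assume that $\sum_\nu|b^*D_\nu a|^2\le v^2$ for all unit vectors $a,b$. Let $0<\eps\le\eta\le v$, let $\Pi$ be the spectral projection of $H$ for $[-\eps,\eps]$,
and let $\mathcal N=\Tr\eta^2(H^2+\eta^2)^{-1}$. Then, with a universal $C$,
$$\E\sum_\nu\|\Pi D_\nu\Pi\|_{HS}^2\le Cv^2\,\frac\eps\eta\,\big(1+\E\,\mathcal N^3\big).$$
\end{lemma}

\begin{proof}
Let $R=(H-\ii\eta)^{-1}$, so that $\|R\|_{HS}^2=\mathcal N/\eta^2$, and put
$$B=\sum_\nu\gamma_\nu D_\nu+\sum_\nu D_\nu(R+R^*)D_\nu,\qquad u_\nu=R^*D_\nu R .$$
Then $R^*BR=\sum_\nu(\gamma_\nu u_\nu-\partial_\nu u_\nu)$ is a Gaussian divergence. The standard $L_2$-bound for divergences \cite[Section~1.3]{Nualart} gives
$$\E\|R^*BR\|_{HS}^2\le\E\sum_\nu\|u_\nu\|_{HS}^2+\E\sum_{\nu,\nu'}\|\partial_{\nu'}u_\nu\|_{HS}^2 .$$
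By the singular value decomposition, $\sum_\nu\|T_1D_\nu T_2\|_{HS}^2\le v^2\|T_1\|_{HS}^2\|T_2\|_{HS}^2$ for any $T_1,T_2$. Hence
\begin{equation}\label{eq: divergence}
\eta^4\,\E\|R^*BR\|_{HS}^2\le v^2\,\E\,\mathcal N^2+4v^4\eta^{-2}\,\E\,\mathcal N^3\le5v^4\eta^{-2}\big(1+\E\,\mathcal N^3\big).
\end{equation}
Take a smooth function $\psi$ supported in $[-2\eta,2\eta]$, with $|\psi|\le2$, $\psi'\geq-C/\eta$, and $\psi(\lambda)=\lambda/\eps$ on $[-\eps,\eps]$.
There are at most $5\mathcal N$ eigenvalues in $[-2\eta,2\eta]$, so
$$|\Tr B\psi(H)|\le\|R^*BR\|_{HS}\,\|(H^2+\eta^2)\psi(H)\|_{HS}\le C\eta^2\sqrt{\mathcal N}\,\|R^*BR\|_{HS}.$$
By \eqref{eq: divergence}, $\E\Tr B\psi(H)\le Cv^2\eta^{-1}(1+\E\,\mathcal N^3)$.

On the other hand, let $\lambda_j,e_j$ be the eigenvalues and eigenvectors of $H$, and put $w_{jk}=\sum_\nu|e_j^*D_\nu e_k|^2\in[0,v^2]$.
Integration by parts gives $\E\Tr B\psi(H)=\E\sum_{j,k}h(\lambda_j,\lambda_k)w_{jk}$, where
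$$h(\lambda,\lambda')=\frac{\psi(\lambda)-\psi(\lambda')}{\lambda-\lambda'}+\frac{\lambda'\,\psi(\lambda)}{\lambda'^2+\eta^2}+\frac{\lambda\,\psi(\lambda')}{\lambda^2+\eta^2}.$$
We have
$$h(\lambda,\lambda')\geq\frac1\eps\,{\bf 1}_{\{|\lambda|,|\lambda'|\le\eps\}}-\frac C\eta\cdot\frac{\eta^2}{\lambda^2+\eta^2}\cdot\frac{\eta^2}{\lambda'^2+\eta^2}.$$
This is clear if $|\lambda|,|\lambda'|\le3\eta$. If, say, $|\lambda'|>3\eta$, then $h=\psi(\lambda)\big(\frac1{\lambda-\lambda'}+\frac{\lambda'}{\lambda'^2+\eta^2}\big)$,
which is $O(\eta/\lambda'^2)$ and vanishes for $|\lambda|>2\eta$. Therefore
$$\E\Tr B\psi(H)\geq\frac1\eps\,\E\sum_\nu\|\Pi D_\nu\Pi\|_{HS}^2-\frac{Cv^2}\eta\,\E\,\mathcal N^2,$$
and the lemma follows.
\end{proof}

We apply Lemma~\ref{l: Wegner} to $H(X)$, conditionally on $X^0$, with $\eps=u\eta$ and $v^2=C\theta/n$; for the quaternionic ensemble we set $\theta=1$.
Since $\alpha<2$, the condition $\eta\le v$ holds for $\theta\geq n^{-c}$. By Proposition~\ref{p: local}(a), the unconditional expectation of $\mathcal N(\eta)^3$ is bounded.
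On the event of Lemma~\ref{l: nondegenerate}, if $s_{\min}(L(X))\le\eps$, then $(b,0)$ and $(0,a)$ lie in the range of $\Pi$, and so
$$\sum_\nu\|\Pi D_\nu\Pi\|_{HS}^2\geq\frac\theta n\,\mathcal V(a,b)\geq cv^2 .$$
Markov's inequality now gives \eqref{eq: small ball}, with a constant which does not depend on $\theta$.

To handle the term $n^{-D}$ we need a crude moment bound. Given $X^0$, the function $f=|\det L(X)|^2$ is a polynomial of degree at most $2rn$ in $O(n^2)$ standard Gaussian variables.
Expansion in Hermite polynomials gives $|f(y)|\le(n+\|y\|)^{Cn}\|f\|_{L_2}$ for every $y$.
By \eqref{eq: small ball}, there is a fixed tuple of bounded norm at which $f\geq n^{-Cn}$. Hence $\|f\|_{L_2}\geq(n+\max_i\|X_i^0\|)^{-Cn}$.
The Carbery--Wright inequality \cite{CW} states that $\Prob\{|f|\le s\|f\|_{L_2}\}\le Cks^{1/k}$ for polynomials of degree at most $k$.
Together with the bound $s_{\min}(L(X))\geq|\det L(X)|\,\|L(X)\|^{1-rn}$, it shows that
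$$\Upsilon:=\log\big(1+\eta^2/s_{\min}(L(X))^2\big)$$
satisfies $\|\Upsilon\|_{L_4}\le n^C$. Using \eqref{eq: small ball} with a large $D$, we conclude that $\|\Upsilon\|_{L_2}\le C$.

Finally, $\log(1+y)\le\frac y{1+y}(1+\log(1+y))$ for $y\geq0$. Hence
$$0\le\log|\det(H(X)-\ii\eta)|-\log|\det H(X)|\le\tfrac12\,\mathcal N(\eta)\,(1+\Upsilon),$$
and the proposition follows from the Cauchy--Schwarz inequality.

\subsection{Further remarks}\label{ss: remarks}

The factor $1/\log t$ in Theorem~\ref{th: main} comes from Markov's inequality for the logarithm of a determinant, and it should not be the truth.
For irreducible pencils with Gaussian entries, \eqref{eq: small ball} gives the bound $C/t$, and for the $k$-th power of a real Gaussian matrix
the correct order is $t^{-1/k}$ \cite{HT}. We expect a bound $Ct^{-c}+Ce^{-cn}$ for every $P$ and all $t\geq1$, under the assumption of finite variance alone.
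The present argument does not give this. In particular, it does not give the two-sided small ball estimate for non-Gaussian powers conjectured in \cite{HT}.
We also do not know whether $n^{1/\alpha}s_{\min}(P(W))$ has a limiting distribution for every $P$.

\end{document}
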